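\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OD}{\mathfrak{o}_D^{\times}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}

\title[Langlands Parameters and Exponential Sums]{On the Langlands Parameter of an Arbitrary Supercuspidal Representation: Exponential Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula for the Langlands parameter of a supercuspidal representation $\pi$ of $GL_n$ over a $p$-adic field, with no restriction on $p$, $n$ or the depth. From the character of the type of $\pi$ we form exponential sums over finite fields. Generically, their $L$-functions satisfy the Riemann hypothesis apart from certain trivial zeros, and we prove that these zeros give the Frobenius eigenvalues of the parameter. Together with the poles of twisted gamma factors, this yields the parameter of every generic supercuspidal representation of a split odd orthogonal group.
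\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$. Bushnell and Kutzko \cite{BK93} constructed all supercuspidal representations $\pi$ of $GL_n(F)$ by compact induction. The local Langlands correspondence \cite{HT01,He00} attaches to each of them an irreducible $n$-dimensional representation $\varphi_\pi$ of the Weil group $W_F$. The problem of the \emph{explicit} correspondence is to compute $\varphi_\pi$ from the inducing data of $\pi$.

The same problem for classical groups leads back to this one. Adrian \cite{A16} proposed to find the parameter of a supercuspidal representation of a classical group by using twisted gamma factors to identify its lift to a general linear group, and then applying the explicit correspondence for that group. He computed the tame $GL_1$-twists for simple supercuspidal representations of $SO_{2\ell+1}$, whose parameters are now known for every $p$ \cite{O19,AHKO}. This method can reach only as far as the explicit correspondence for $GL_n$ does.

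For $GL_n$, the essentially tame case is understood \cite{BH10}, and Bushnell and Henniart \cite{BH14b} have largely reduced the general case to the totally wild one. There, descriptions of $\varphi_\pi$ are available in degree $p$ \cite{Ku80,Mo90} and for epipelagic representations \cite{BH14a,IT23}; for Carayol representations one knows the ramification structure \cite{BH19}. Particular families have also been treated through affinoids in the Lubin--Tate tower \cite{Y10,BW16,Mi16}. The recent formulas of \cite{CF26,LS26} assume tameness. Scholze's characterization of the correspondence \cite{S13} covers every $\pi$, but its test functions are defined by the cohomology of deformation spaces. We know of no published elementary formula that is valid for all $\pi$. The purpose of this paper is to prove one.

We now describe it, using the notation of \S\ref{notation}. In particular $k_f$ is the extension of degree $f$ of the residue field $\mathbb{F}_q$, $W(k_f)$ is the ring of integers of the corresponding unramified extension of $F$, $\sigma$ is its Frobenius, and $[x]$ is a Teichm\"uller lift. Let $\pi$ be supercuspidal with unitary central character. We attach to it:
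\begin{itemize}
\item its type $\lambda$ on $GL_n(\oo)$, an irreducible representation of some finite group $GL_n(\oo/\varpi^m)$ (see \S\ref{supercuspidals});
\item its Jacquet--Langlands transfer $\pi'$ to $D^\times$, where $D$ is the central division algebra of invariant $1/n$;
\item the number $t$ of unramified characters $\chi$ with $\pi\otimes\chi\cong\pi$. In the totally wild case $t=1$.
\end{itemize}

Let $L/F$ be any finite extension, of residue degree $f_L$. Let $\varpi_L$ be a uniformizer of $L$, with Eisenstein polynomial $E$ over $W(k_{f_L})$. Let $L_\infty$ be obtained from $L$ by adjoining a compatible system of $p$-power roots of $\varpi_L$, and let $I_\infty$ be the inertia group of $L_\infty$. For a multiple $f$ of $f_L$, let $\Fr_f\in W_{L_\infty}$ be a lift of the geometric Frobenius of $k_f$. Put
\[
\xi(x)=\frac{\varpi}{E(0)}\,E([x]),\qquad B_f=W(k_f)^\times\times W(k_f)^{n-1}.
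\]
For $b=(b_0,\dots,b_{n-1})\in B_f$, consider the companion matrix
\[
A_b(x,u)=\begin{pmatrix}
0&1&&\\
&&\ddots&\\
&&&1\\
b_0\,\xi(x)&[u_1]+\varpi b_1&\cdots&[u_{n-1}]+\varpi b_{n-1}
\end{pmatrix}.
\]
It is invertible when $x\neq0$. If $A\in GL_n(W(k_s))$, the product $\sigma^{s-1}(A)\cdots\sigma(A)A$ determines a conjugacy class $\Sh_s(A)$ in $GL_n(\oo/\varpi^m)$, the Shintani norm of $A$. For $a=(a_0,\dots,a_{n-1})\in k_f^n$, define
\[
S_r(a,b)=\sum_{x\in k_{fr}^\times}\ \sum_{u\in k_{fr}^{n-1}}
\overline{\tr\lambda\big(\Sh_{fr}A_b(x,u)\big)}\ \psi_{fr}\Big(a_0x+\sum_{i=1}^{n-1}a_iu_i\Big),
\]
\[
Z_{a,b}(T)=\exp\Big((-1)^{n-1}\sum_{r\geq1}S_r(a,b)\frac{T^r}{r}\Big).
\]
This is a rational function of $T$. We call a reciprocal zero or pole \emph{trivial} if its absolute value is $q^{f(n-1)/2}$. Let $Z^{\mathrm{triv}}_{a,b}(T)$ be the product of the corresponding factors $(1-\alpha T)^{\pm1}$, and let $z(a,b)$ be the sum of the trivial reciprocal zeros minus the sum of the trivial reciprocal poles. Finally, let $d_b\in D^\times$ have the same characteristic polynomial as $\sigma^{f-1}(A)\cdots\sigma(A)A$, where $A=A_b(0,0)$.

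We prove the following in \S\ref{computationofZ}.

\begin{thm}\label{maintheorem}
Fix $\pi$, $L$ and $\varpi_L$, and let $f$ run over the multiples of $f_L$.
\begin{enumerate}
\item Suppose that $(a,b\bmod\varpi^m)$ avoids a certain proper closed subvariety, independent of $f$. Then $Z_{a,b}(T)$ is a polynomial, its nontrivial reciprocal zeros have absolute value $q^{fn/2}$, and
\[
\prod_{j=0}^{t-1}Z^{\mathrm{triv}}_{a,\sigma^jb}(T)
=\det\Big(1-q^{\frac{f(n-1)}{2}}\,T\,\varphi_\pi(\Fr_f)\otimes\pi'(d_b)^{-1}\ \Big|\ \varphi_\pi^{I_\infty}\otimes\pi'\Big).
\]
\item With Haar probability measures on $k_f^n$ and $B_f$,
\[
\tr\big(\Fr_f\mid\varphi_\pi^{I_\infty}\big)
=q^{-\frac{f(n-1)}{2}}\int_{B_f}\int_{k_f^n}z(a,b)\,\tr\pi'(d_b)\,da\,db+O(q^{-f}).
\]
\end{enumerate}
\end{thm}

After an unramified twist, the central character of $\pi$ has finite order. We then obtain the character of $\varphi_\pi$ on all elements of positive degree, which determines $\varphi_\pi$.

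\begin{cor}\label{reciprocity}
Suppose that the central character of $\pi$ has finite order, and let $w\in W_F$ have degree $f_0>0$. Let $L$ be any sufficiently large finite extension of $F$ fixed by $w$. Then, with $f=f_0(1+N!)$,
\[
\tr\varphi_\pi(w)=\lim_{N\to\infty}\ q^{-\frac{f(n-1)}{2}}\int_{B_f}\int_{k_f^n}z(a,b)\,\tr\pi'(d_b)\,da\,db .
\]
\end{cor}

For almost every $b$, the number $(-1)^{n-1}\tr\pi'(d_b)$ is the value of the character of $\pi$ at a regular elliptic element with the characteristic polynomial of $d_b$. So the right side involves only the character of $\pi$, the character of its type, and an Eisenstein polynomial. It does have limitations. It gives the character of $\varphi_\pi$ rather than a presentation of $\varphi_\pi$ as an induced representation, and the sums are long. The proof uses the work of Harris and Taylor, so it is not a new construction of the correspondence.

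The proof has two steps. The sums $S_r$ come from the equation
\[
\sigma^ny=v_0\,\xi(x)\,y+v_1\,\sigma y+\dots+v_{n-1}\,\sigma^{n-1}y
\]
in truncated Witt vectors, which defines a finite cover of an algebraic variety over a finite field. This is a Witt vector version of the division equation of an elliptic module \cite{Dr74}. In step one we show that the nearby cycles of this cover along $x=0$ compute the cohomology of the Lubin--Tate tower of the characteristic zero field $F$ (Theorem \ref{supersingular}), and that their $\lambda$-part vanishes off the supersingular locus (Theorem \ref{vanishing}). In step two we twist by a generic additive character. This removes all contributions from infinity, so that the nearby cycles are the only source of impurity in $Z_{a,b}(T)$.

Several ideas come from earlier work. Genestier and Lafforgue \cite{GL17} use nearby cycles on truncated shtukas in equal characteristic. The comparison of two tubes through a space of trivializations of a Breuil--Kisin--Fargues module follows Gleason \cite{Gl21}. Theorem \ref{vanishing} adapts Boyer's trick \cite{Bo99}, and step two is the method of Katz and Laumon \cite{KL85}.

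The paper is arranged as follows. In \S\ref{lubintate} we state what we need about formal modules and the Lubin--Tate tower, and in \S\ref{supercuspidals} we extract the part of its cohomology that belongs to $\pi$. In \S\ref{sheaf} we define the sheaf behind the sums $S_r$. Its nearby cycles are computed in \S\ref{firstcomputation} and \S\ref{secondcomputation}. We prove Theorem \ref{maintheorem} and Corollary \ref{reciprocity} in \S\ref{computationofZ}, and return to odd orthogonal groups in \S\ref{orthogonal}.

\section{Notation}\label{notation}

Let $\oo$ be the ring of integers of $F$, $\varpi$ a uniformizer and $k=\mathbb{F}_q$ the residue field. Fix a nontrivial character $\psi$ of $\mathbb{F}_p$, and put $\psi_s=\psi\circ\mathrm{Tr}_{k_s/\mathbb{F}_p}$. A geometric Frobenius in $W_F$ has degree $1$ and corresponds to a uniformizer under class field theory. We put $|w|=q^{-\deg w}$. We fix a prime $l\neq p$ and an isomorphism $\overline{\mathbb{Q}}_l\cong\mathbb{C}$. Cohomology is geometric, with coefficients $\overline{\mathbb{Q}}_l$ unless others are shown. We write $K=GL_n(\oo)$.

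For a perfect $k$-algebra $R$, let $W(R)$ be the ring of $\oo$-Witt vectors. Its elements have unique expansions $\sum_{j\geq0}[r_j]\varpi^j$, and $\sigma$ raises each $r_j$ to the $q$-th power. Put $W_m=W/\varpi^m$. Given $A\in GL_n(W_m(k_s))$, Lang's theorem provides $g\in GL_n(W_m(\kb))$ with $\sigma(g)=Ag$. We define $\Sh_s(A)$ to be the conjugacy class of
\[
g^{-1}\sigma^s(g)=g^{-1}\big(\sigma^{s-1}(A)\cdots\sigma(A)A\big)g\in GL_n(\oo/\varpi^m).
\]

Let $C$ be the completion of $\overline{F}$ and $C^\flat$ its tilt. The letter $S$ denotes an affinoid perfectoid space $\mathrm{Spa}(R,R^+)$ over $C^\flat$, with untilt $(R^\sharp,R^{\sharp+})$ over $C$. Put
\[
\Rb=R^+/R^{\circ\circ}=R^{\sharp+}/R^{\sharp\circ\circ},\qquad J(S)=\ker\big(W(R^+)\to W(\Rb)\big),
\]
and define $J_m$ in the same way with $W_m$. Let $\DD$ be the open unit disc, so that $\DD(S)=R^{\circ\circ}$. The coordinates $r_j$ give isomorphisms of v-sheaves $J\cong\DD^{\mathbb{N}}$ and $J_m\cong\DD^m$. We regard rigid spaces over $C$ or $C^\flat$ as v-sheaves over $C^\flat$. This does not change their cohomology with coefficients $\mathbb{Z}/l^r$ \cite[\S\S14--15]{S17}.

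\section{The cohomology of the Lubin--Tate tower}\label{lubintate}

In this section we state the two main results that we import. A \emph{$\varpi$-divisible $\oo$-module} over an $\oo$-algebra is a $p$-divisible group with an action of $\oo$ that induces the structural action on its Lie algebra.

\begin{thm}[{\cite[Theorem 17.5.2]{SW20}, \cite{La18}, \cite{ALB23}}]\label{dieudonne}
Let $A=W(A^\flat)/\xi$ be an integral perfectoid $\oo$-algebra; a perfect $k$-algebra is allowed, with $\xi=\varpi$. There is an anti-equivalence, compatible with base change in $A$, between
\begin{itemize}
\item $\varpi$-divisible $\oo$-modules $G$ over $A$ of height $n$ and dimension $1$;
\item projective $W(A^\flat)$-modules $N$ of rank $n$ with a $\sigma$-linear endomorphism $\Phi$ such that the cokernel of $\sigma^*N\to N$ is an invertible $A$-module.
\end{itemize}
If $A=R^{\sharp+}$, the Tate module of the generic fibre of $G$ is the local system $\Hom_{\Phi}(N,W(R))$.
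\end{thm}

\begin{rmk}
The references treat $\oo=\mathbb{Z}_p$; for the Tate module see \cite[\S5.4]{ALB23}. The passage to general $\oo$ is the usual one, as in \cite[\S2]{S13}. The contravariant module of $G$ splits according to the embeddings of $k$. The cokernel of its Frobenius is the dual of $\mathrm{Lie}\,G$, up to a line bundle. So the condition on the Lie algebra says that this cokernel lies in the component of the structural embedding and is killed by $\xi$. One takes for $N$ that component, and for $\Phi$ the $[k:\mathbb{F}_p]$-th power of Frobenius.
\end{rmk}

For $b\in B_f$, let $N_b$ be the $W(k_f)$-module with basis $e_b,\Phi e_b,\dots,\Phi^{n-1}e_b$ and
\begin{equation}\label{Nb}
\Phi^ne_b=\varpi\sum_{i=0}^{n-1}b_i\Phi^ie_b .
\end{equation}
Since $\Phi$ is topologically nilpotent, $N_b$ corresponds to a formal $\oo$-module $H_b$ over $k_f$. Let $H$ be the module over $k$ given by $b=(1,0,\dots,0)$. Then $\mathrm{End}(H_{\kb})$ is the maximal order $\oo_D$ of $D$, and the $q$-Frobenius $\Pi$ of $H$ is a uniformizer. We normalize the valuation of $D$ by $v_D(\Pi)=1$. Every $H_b$ is isomorphic to $H$ over $\kb$. Its $q^f$-Frobenius therefore gives an element $d_b\in\OD\Pi^f$, well defined up to conjugation by $\OD$. It acts on $N_b$ as $\Phi^f$, so it has the characteristic polynomial prescribed in \S\ref{introduction}.

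Let $M$ be the generic fibre over $C$ of the deformation space of $H$. Then
\begin{equation}\label{pointsofM}
M(S)=\big\{(G,\iota):\ G\text{ over }R^{\sharp+},\ \iota:H_{\Rb}\xrightarrow{\sim}G_{\Rb}\big\}/\cong,
\end{equation}
and the pairs $(G,\iota)$ have no nontrivial automorphisms. Indeed, the standard description \cite{Dr74} has $R^{\sharp+}/\epsilon$ in place of $\Rb$, with a limit over pseudo-uniformizers $\epsilon$. Given $(G,\iota)$ as in \eqref{pointsofM}, the group $G$ is formal and its finitely many Hasse invariants vanish modulo some $\epsilon$. The scheme of isomorphisms between two formal $\oo$-modules of exact height $n$ is pro-finite \'etale. Hence $\iota$ lifts uniquely along the nil ideal $R^{\sharp\circ\circ}/\epsilon$.

Let $M_m\to M$ be the $GL_n(\oo/\varpi^m)$-torsor of bases of $G[\varpi^m]$, and put $\Psi^i=\varinjlim_mH^i(M_m)$. This space carries commuting actions of $K$ and of
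\[
\Gamma=\{(d,w)\in D^\times\times W_F:\ v_D(d)+\deg w=0\}.
\]
The group $\OD$ acts smoothly, by changing $\iota$. If we regard $M$ as the deformation space of $H_b$, the natural Galois action of an element $w$ of degree $sf$ is the action of $(d_b^{-s},w)$.

For an irreducible smooth representation $\rho$ of $D^\times$, put $\Psi^i(\rho)=\Hom_{\OD}(\rho,\Psi^i)$. An element $w\in W_F$ acts on it by $h\mapsto(d,w)\circ h\circ\rho(d)^{-1}$, for any $d$ with $(d,w)\in\Gamma$. The action of $K$ extends to an admissible action of $GL_n(F)$ commuting with $W_F$.

\begin{thm}[{\cite[Theorems VII.1.3, VII.1.5]{HT01}, \cite{Mi10}}]\label{harristaylor}
The representation $\Psi^i(\rho)$ has no supercuspidal subquotient unless $i=n-1$ and $\rho$ is the Jacquet--Langlands transfer of a supercuspidal representation $\tau$. In that case its supercuspidal part is $\tau^\vee\otimes\varphi_\tau|\cdot|^{(1-n)/2}$.
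\end{thm}

We will also need to know how the elements $d_b$ are distributed.

\begin{lem}\label{equidistribution}
Let $h$ be a locally constant function on $\OD\Pi^f$, invariant under conjugation by $\OD$. Then $\int_{B_f}h(d_b)\,db=\int_{\OD}h(g\Pi^f)\,dg$, for Haar probability measures.
\end{lem}

\begin{proof}
Let $N$ be the module of $H_{\kb}$, and let $\tau=1\otimes\sigma$ be the operator given by its $k$-structure. Write $g^*$ for the endomorphism of $N$ induced by $g\in\oo_D$. Then $\Phi=\Pi^*\tau$ and $\Phi^n=\varpi\tau^n$. If $e\in N\setminus\Phi N$, the vectors $e,\dots,\Phi^{n-1}e$ form a basis, and we define $b(e)$ by $\tau^ne=\sum_ib_i(e)\Phi^ie$. The vectors $e$ with $b(e)=b$ correspond to the isomorphisms $N_b\otimes W(\kb)\cong N$. For such an $e$ and $b\in B_f$, we have $b(\tau^fe)=b$, so $\tau^fe=g^*e$ for some $g\in\OD$. The $k_f$-structure of $N_b$ is then given by $(g^*)^{-1}\tau^f$. Hence $d_b^*=\Phi^f\tau^{-f}g^*$, that is, $d_b=g\Pi^f$.

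Choose $s$ such that $h(g\Pi^f)$ depends only on $g$ modulo $\varpi^s$, and reduce everything modulo $\varpi^s$. The map $e\mapsto b(e)$ remains defined and surjective. If $b(e)=b(e')$ modulo $\varpi^s$, the linear automorphism $\Phi^ie\mapsto\Phi^ie'$ of $N/\varpi^s$ commutes with $\Phi$ and $\tau^n$. Since $N^{\tau^n=1}$ is free of rank one over $W(k_n)[\Phi]/(\Phi^n-\varpi)$, this automorphism comes from a unique element of $(\oo_D/\varpi^s)^\times$. So the fibres of $e\mapsto b(e)$ are torsors under that group. Moreover $b(e)$ is $k_f$-rational exactly when $\tau^fe=g^*e$ for some $g\in(\oo_D/\varpi^s)^\times$. By Lang's theorem, each $g$ arises from $q^{fns}-q^{f(ns-1)}$ vectors $e$. This number does not depend on $g$, which proves the lemma.
\end{proof}

\section{The supercuspidal representations of $GL_n$}\label{supercuspidals}

From now on $\pi$ is an irreducible supercuspidal representation of $GL_n(F)$ with unitary central character. It contains a maximal simple type on a subgroup of $K$. Let $\lambda$ be the representation of $K$ induced from it. Then $\lambda$ is irreducible and occurs once in $\pi$, and the irreducible representations of $GL_n(F)$ that contain $\lambda$ are the unramified twists of $\pi$ \cite{BK93,P05}. Fix $m\geq1$ such that $\lambda$ factors through $GL_n(\oo/\varpi^m)$.

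\begin{lem}\label{cuspidal}
Let $1\leq r<n$, and let $U_r$ be the unipotent radical of the standard parabolic subgroup of type $(r,n-r)$. Then $\lambda^{U_r(\oo)}=0$.
\end{lem}

\begin{proof}
Otherwise $\lambda^{U_r(\oo)}$ contains an irreducible representation of $GL_r(\oo)\times GL_{n-r}(\oo)$, which occurs in some irreducible representation $\nu$ of $GL_r(F)\times GL_{n-r}(F)$. By the Iwasawa decomposition and Frobenius reciprocity, $\lambda$ occurs in the parabolic induction of $\nu$. That induction then has a supercuspidal subquotient, which is impossible.
\end{proof}

Put $V=(\Psi^{n-1}\otimes\lambda)^K$, a finite-dimensional representation of $\Gamma$. Let $V^{(j)}$ be the same space, with $(d,w)$ acting as $(\Pi^jd\Pi^{-j},w)$.

\begin{lem}\label{structureofV}
We have $(\Psi^i\otimes\lambda)^K=0$ for $i\neq n-1$. As representations of $\Gamma$,
\begin{equation}\label{sumformula}
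\bigoplus_{j=0}^{t-1}V^{(j)}\cong\pi'\otimes\varphi_\pi|\cdot|^{(1-n)/2}.
\end{equation}
For $w\in W_F$ of degree $f$,
\begin{equation}\label{averageformula}
\int_{\OD\Pi^f}\tr\big((d^{-1},w)\mid V\big)\,\tr\pi'(d)\,dd=q^{\frac{f(n-1)}{2}}\tr\varphi_\pi(w),
\end{equation}
where the coset has volume one.
\end{lem}

\begin{proof}
By Theorem \ref{harristaylor} and the properties of $\lambda$, the space $(\Psi^i(\rho)\otimes\lambda)^K$ vanishes unless $i=n-1$ and $\rho$ is an unramified twist of $\pi'$. Every irreducible smooth representation of $\OD$ occurs in some $\rho$. This gives the first assertion, and shows that every $\OD$-constituent of $V$ occurs in $\pi'$. The same theorem gives
\[
\Hom_{\OD}(\pi',V)\cong\varphi_\pi|\cdot|^{(1-n)/2}.
\]
The left side of \eqref{averageformula} is the trace of $w$ on this space.

The Jacquet--Langlands transfer commutes with twisting. So by Clifford theory, $\pi'|_{\OD}$ is a sum of $t$ distinct irreducible representations $\rho_i$, $i\in\mathbb{Z}/t$, with $\pi'(\Pi)\rho_i=\rho_{i+1}$. The map
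\[
\pi'\otimes\Hom_{\OD}(\pi',V)\to\bigoplus_{j=0}^{t-1}V^{(j)},\qquad y\otimes h\mapsto\big(h(\pi'(\Pi^j)y)\big)_j,
\]
is $\Gamma$-equivariant. It carries $\rho_i\otimes\Hom_{\OD}(\rho_{i+j},V)$ isomorphically onto the $\rho_{i+j}$-isotypic part of $V$, placed in the $j$-th summand. It is therefore bijective, which proves \eqref{sumformula}.
\end{proof}

By \eqref{sumformula}, the inertia group of $F$ acts on $V$ through a finite quotient, and the eigenvalues of $(d,w)$ on $V$ have absolute value $q^{(n-1)\deg(w)/2}$.

\section{The sheaf attached to a type}\label{sheaf}

In this section we define the sheaf whose Frobenius traces appear in $S_r(a,b)$, and express its nearby cycles in terms of tubes.

Fix $L$, $\varpi_L$ and $L_\infty$ as in \S\ref{introduction}. Let $\mathcal{V}=W_m^\times\times W_m^{n-1}$, with coordinates $v=(v_0,\dots,v_{n-1})$. It is the perfection of $\mathbb{G}_m\times\A^{mn-1}$. We do not distinguish a variety from its perfection, since they have the same \'etale site and the same points over finite fields. Over $k_{f_L}$, put $X=\A^1\times\mathcal{V}$, let $x$ be the first coordinate, and let $j:X^\circ\to X$ be the open set $x\neq0$. Consider the operator
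\[
P_v=\sigma^n-v_{n-1}\sigma^{n-1}-\dots-v_1\sigma-v_0\,\xi(x)
\]
on $W_m$. Its companion matrix $A$ is invertible on $X^\circ$, because modulo $\varpi$ the element $\xi(x)$ is a nonzero constant times a power of $x$. By Lang's theorem, the solutions of $\sigma(g)=Ag$ in $GL_n(W_m)$ form a finite \'etale $GL_n(\oo/\varpi^m)$-torsor
\[
Y\to X^\circ .
\]
Writing $g=(\sigma^{i-1}y_j)$, we see that $Y$ parameterizes bases $(y_1,\dots,y_n)$ of $\ker P_v$. Let $\LL$ be the lisse sheaf on $X^\circ$ associated with $Y$ and $\lambda$. At a point of $X^\circ(k_s)$ the arithmetic Frobenius sends $g$ to $g\cdot g^{-1}\sigma^s(g)$. So the trace of the geometric Frobenius on $\LL$ is
\begin{equation}\label{traceofL}
\overline{\tr\lambda(\Sh_sA)}.
\end{equation}

The chosen roots of $\varpi_L$ define an element $x^\flat\in C^\flat$. By the theory of the field of norms \cite{W83}, the map $x\mapsto x^\flat$ makes $C^\flat$ a completed algebraic closure of $k_{f_L}((x))$, and identifies the absolute Galois group of that field with $\mathrm{Gal}(\overline{F}/L_\infty)$. Fontaine's map $W(\oo_{C^\flat})\to\oo_C$ sends $[x^\flat]$ to $\varpi_L$. Since $E$ is Eisenstein, the element $\xi=\xi(x^\flat)$ generates its kernel. Thus $R^{\sharp+}=W(R^+)/\xi$ for every $S$, and $\xi\equiv\varpi$ modulo $J$.

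Let $R\Psi\LL$ be the nearby cycles of $\LL$ along $x=0$. For $c\in\mathcal{V}(\kb)$, the \emph{tube} of $c$ is the open polydisc
\[
\mathcal{D}_c=c+J_m^n
\]
over $C^\flat$. It maps to $X^\circ$ by $v\mapsto(x^\flat,v)$, and we let $Y_c\to\mathcal{D}_c$ be the pullback of $Y$. The stalk of the nearby cycles is the cohomology of the tube \cite[Theorem 3.1, Corollary 3.5]{Be96}. Therefore
\begin{equation}\label{stalk}
(R^i\Psi\LL)_c\cong\big(H^i(Y_c)\otimes\lambda\big)^K,
\end{equation}
compatibly with the stabilizer of $c$ in $\mathrm{Gal}(\overline{F}/L_\infty)$.

\begin{lem}\label{acyclic}
Let $h:Y'\to Y''$ be a map of small v-sheaves over $C^\flat$, and let $I$ be a countable set. Suppose that $Y'\times_{Y''}S\cong S\times\DD^I$ over $S$ for every $S\to Y''$. Then $h$ induces an isomorphism on cohomology with coefficients $\Lambda=\mathbb{Z}/l^r$.
\end{lem}

\begin{proof}
It is enough to show that $\Lambda\to Rh_*\Lambda$ is an isomorphism, hence that $R\Gamma(S,\Lambda)=R\Gamma(S\times\DD^I,\Lambda)$. This holds with a closed disc in place of $\DD^I$, because a closed disc over a geometric point has trivial cohomology \cite{Hu96} and base change holds for qcqs maps \cite[Proposition 17.6]{S17}. By induction and passage to the limit \cite[Proposition 14.9]{S17}, it holds for a countable product of closed discs. Each element of $R^{\circ\circ}$ is divisible in $R^+$ by a pseudo-uniformizer of $C^\flat$, so $\DD^I$ is the filtered union of such products. The cohomology of the union is the derived limit of a constant system.
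\end{proof}

\section{The computation of $R\Psi\LL$ at a supersingular point}\label{firstcomputation}

We call $c\in\mathcal{V}(\kb)$ \emph{supersingular} if $\varpi$ divides $c_1,\dots,c_{n-1}$. Such a point is the reduction modulo $\varpi^m$ of
\[
\tilde c=(b_0,\varpi b_1,\dots,\varpi b_{n-1})
\]
for some $b\in B_f$ with $f_L\mid f$. We fix such a $b$, and regard $M$ as the deformation space of $H_b$.

Put $\widetilde{\mathcal{D}}=\tilde c+J^n$. For $v\in\widetilde{\mathcal{D}}(S)$, let $N(v)$ be the $W(R^+)$-module with basis $e,\Phi e,\dots,\Phi^{n-1}e$ and
\begin{equation}\label{Nv}
\Phi^ne=v_0\,\xi\,e+\sum_{i=1}^{n-1}v_i\Phi^ie .
\end{equation}
The cokernel of $\sigma^*N(v)\to N(v)$ is $W(R^+)/\xi=R^{\sharp+}$. Comparing with \eqref{Nb}, we see that $e\mapsto e_b$ identifies $N(v)\otimes W(\Rb)$ with $N_b\otimes W(\Rb)$. By Theorem \ref{dieudonne} and \eqref{pointsofM}, we obtain a map
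\[
\mu:\widetilde{\mathcal{D}}\to M .
\]

\begin{lem}\label{fibres}
For every $S\to M$ we have $\widetilde{\mathcal{D}}\times_MS\cong S\times\DD^{\mathbb{N}}$.
\end{lem}

\begin{proof}
A point of $M(S)$ is a module $(N,\Phi)$ as in Theorem \ref{dieudonne}, with an isomorphism $N/JN\cong N_b\otimes W(\Rb)$. Let $e\in N$ be any lift of $e_b$. Since $J$ lies in the Jacobson radical of $W(R^+)$, the vectors $e,\dots,\Phi^{n-1}e$ form a basis of $N$. Write $\Phi^ne=v'e+\sum_{i\geq1}v_i\Phi^ie$. The cokernel of $\sigma^*N\to N$ is $W(R^+)/v'$, and it is an invertible module over $W(R^+)/\xi$. So $v'$ and $\xi$ generate the same ideal. As $\xi$ is not a zero divisor, $v'=v_0\xi$ for a unique unit $v_0$. Reducing modulo $J$, and using that $\varpi$ is not a zero divisor in $W(\Rb)$, we get $v\in\widetilde{\mathcal{D}}(S)$.

Thus a lift $e$ is the same as a point $v$ together with an isomorphism $N(v)\cong N$ that respects the identifications modulo $J$. That isomorphism is unique when it exists, because the pairs in \eqref{pointsofM} have no automorphisms. So the fibre of $\mu$ is the set of lifts of $e_b$, functorially in $S$. After fixing one lift, this set is $JN\cong J^n\cong\DD^{\mathbb{N}}$.
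\end{proof}

\begin{thm}\label{supersingular}
There are $GL_n(\oo/\varpi^m)$-equivariant isomorphisms
\[
H^i(Y_c)\cong H^i(M_m)
\]
under which an element $w\in W_{L_\infty}$ of degree $sf$ acts as $(d_b^{-s},w)$. In particular $(R\Psi\LL)_c\cong V[1-n]$.
\end{thm}

\begin{proof}
A $\Phi$-equivariant map $N(v)\to W(R)$ is determined by the image $y$ of $e$, and by \eqref{Nv} the only condition on $y$ is $P_vy=0$. By Theorem \ref{dieudonne}, the pullback of $G[\varpi^m]$ along $\mu$ is therefore the kernel of $P_v$ on $W_m$. Hence
\[
\widetilde Y:=Y_c\times_{\mathcal{D}_c}\widetilde{\mathcal{D}}=M_m\times_M\widetilde{\mathcal{D}}
\]
as $GL_n(\oo/\varpi^m)$-torsors over $\widetilde{\mathcal{D}}$. The truncation $\widetilde{\mathcal{D}}\to\mathcal{D}_c$ is a projection with fibre $\DD^{\mathbb{N}}$. By Lemmas \ref{fibres} and \ref{acyclic}, both maps
\[
Y_c\leftarrow\widetilde Y\rightarrow M_m
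\]
induce isomorphisms on cohomology with coefficients $\mathbb{Z}/l^r$, and so with coefficients $\overline{\mathbb{Q}}_l$. The diagram is built from $x^\flat$, $E$ and $b$ alone. It is therefore equivariant for the elements of $\mathrm{Gal}(\overline{F}/L_\infty)$ that fix $k_f$. Their action on $H^i(M_m)$ was described in \S\ref{lubintate}. The last assertion follows from \eqref{stalk} and Lemma \ref{structureofV}.
\end{proof}

\section{The computation of $R\Psi\LL$ at the remaining points}\label{secondcomputation}

In this section $c\in\mathcal{V}(\kb)$ is not supersingular, and $r\geq1$ is the least positive index such that $c_r$ is a unit. We work in skew polynomial and power series rings in $\sigma$, with $\sigma\cdot\alpha=\sigma(\alpha)\cdot\sigma$. For $v\in\mathcal{D}_c(S)$, the operator $P_v$ has coefficients in $W_m(R^+)$. Its reduction modulo $J_m$ is an operator $\overline P$ over $W_m(\kb)$ that depends only on $c$.

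\begin{lem}\label{factorization}
There is a unique factorization $P_v=QP^0$ in $W_m(R^+)[\sigma]$ such that $P^0$ is monic of degree $r$ and $Q$ is monic with invertible constant term $q_0$. It reduces to the analogous factorization $\overline P=\overline Q\,\overline P{}^0$. Write
\[
P^0=\sigma^r-v^0_{r-1}\sigma^{r-1}-\dots-v^0_1\sigma-v^0_0\,\xi,\qquad v_0^0=v_0/q_0 .
\]
Then $v\mapsto(v^0,Q)$ is an isomorphism $\mathcal{D}_c\cong\mathcal{D}_{c^0}\times(\overline Q+J_m^{n-r})$, where $c^0$ is a supersingular point for the rank $r$.
\end{lem}

\begin{proof}
This is Weierstrass preparation. Put $A=W_m(R^+)$. The coefficients of $P_v$ in degrees less than $r$ lie in an ideal $\mathfrak{a}=(\varpi,[\epsilon])$, with $\epsilon$ a pseudo-uniformizer. The ring $A$ is $\mathfrak{a}$-adically complete, and $\sigma(\mathfrak{a})\subset\mathfrak{a}$. Write $P_v=U\sigma^r+P'$, where $U$ is a unit of $A[[\sigma]]$ and $P'$ has coefficients in $\mathfrak{a}$. The map
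\[
A[[\sigma]]\times A[\sigma]_{\deg<r}\to A[[\sigma]],\qquad(G,G')\mapsto GP_v+G',
\]
differs from the $A$-linear bijection $(G,G')\mapsto GU\sigma^r+G'$ by a map that raises the $\mathfrak{a}$-adic order of the coefficients. So it is bijective.

Write $\sigma^r=GP_v+G'$, and put $P^0=\sigma^r-G'=GP_v$. Modulo $\mathfrak{a}$ we find $GU\equiv1$ and $P^0\equiv\sigma^r$. So $G$ is a unit, and division by $P^0$ is unique in the same sense. Comparing $P_v=G^{-1}P^0$ with polynomial division by $P^0$ shows that $Q=G^{-1}$ is a monic polynomial of degree $n-r$. Any factorization of the required kind gives a division of $\sigma^r$ by $P_v$, so the factorization is unique.

The same argument applies over $W_m(\kb)$ and $W_m(\Rb)$ with $\mathfrak{a}=(\varpi)$, and uniqueness gives compatibility with reduction. Since $\overline P{}^0\equiv\sigma^r$ modulo $\varpi$, the reduction $c^0$ of $v^0$ is supersingular. The inverse of $v\mapsto(v^0,Q)$ is given by multiplying the factors and setting $v_0=q_0v_0^0$.
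\end{proof}

\begin{thm}\label{vanishing}
If $c$ is not supersingular, then $(R\Psi\LL)_c=0$.
\end{thm}

\begin{proof}
On $\mathcal{D}_c$, the kernels of $P^0$, $P_v$ and $Q$ are local systems of free $\oo/\varpi^m$-modules of ranks $r$, $n$ and $n-r$. By counting, the sequence
\[
0\to\ker P^0\to\ker P_v\xrightarrow{P^0}\ker Q\to0
\]
is exact. As $q_0$ is a unit of $W_m(R^+)$, the sheaf $\ker Q$ is finite \'etale over $R^+$. The pair $(R^+,R^{\circ\circ})$ is henselian, so $\ker Q$ is constant. Fix a basis $\bar z_1,\dots,\bar z_{n-r}$ of $\ker\overline Q$ in $W_m(\kb)$, and let $z_i\in\bar z_i+J_m$ be the unique lifts in $\ker Q$. Conversely, for arbitrary $z_i\in\bar z_i+J_m$ the matrix $(\sigma^{i-1}z_j)$ is invertible, because its reduction is. So the $z_i$ are killed by a unique monic $Q$ of degree $n-r$, and $Q$ reduces to $\overline Q$. By Lemma \ref{factorization},
\begin{equation}\label{coordinates}
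\mathcal{D}_c\cong\mathcal{D}_{c^0}\times\prod_{i=1}^{n-r}(\bar z_i+J_m).
\end{equation}

Let $Y^+\subset Y_c$ be the open and closed subspace of bases such that $P^0y_i=0$ for $i\leq r$ and $P^0y_{r+i}=z_i$ for $i\leq n-r$. The group $K$ is transitive on surjections $(\oo/\varpi^m)^n\to\ker Q$. So $Y_c$ is the disjoint union of the translates of $Y^+$, and $H^*(Y_c)=\mathrm{Ind}_{K^+}^KH^*(Y^+)$, where $K^+$ is the stabilizer of $Y^+$. The group $K^+$ contains $U_r(\oo)$.

We now solve the equations $P^0y=z_i$. We claim that if $y\in W_m(R)$ and $P^0y\in J_m$, then $y\in J_m$. Indeed, let $y_0\in R$ be the reduction of $y$ modulo $\varpi$. It is a root of a monic polynomial of degree $q^r$ whose other coefficients lie in $R^{\circ\circ}$, so $y_0\in R^{\circ\circ}$. Subtracting $[y_0]$ and dividing by $\varpi$, we conclude by induction on $m$. Next, $\overline P{}^0$ is bijective on $W_m(\kb)$, since it is congruent to $\sigma^r$ modulo $\varpi$. Let $\bar y_i$ satisfy $\overline P{}^0\bar y_i=\bar z_i$. By the claim, $P^0y\in\bar z_i+J_m$ if and only if $y\in\bar y_i+J_m$. With \eqref{coordinates}, this gives
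\[
Y^+\cong Y_{c^0}\times\prod_{i=1}^{n-r}(\bar y_i+J_m),
\]
where $Y_{c^0}$ records $(v^0,y_1,\dots,y_r)$ and the other factors record $y_{r+1},\dots,y_n$.

By Lemma \ref{acyclic}, the projection $Y^+\to Y_{c^0}$ is an isomorphism on cohomology. It is invariant under $U_r(\oo)$, so that group acts trivially on $H^*(Y^+)$. Therefore
\[
\big(H^*(Y_c)\otimes\lambda\big)^K=\big(H^*(Y^+)\otimes\lambda\big)^{K^+}\subset H^*(Y^+)\otimes\lambda^{U_r(\oo)}.
\]
The last space is zero by Lemma \ref{cuspidal}, and \eqref{stalk} finishes the proof.
\end{proof}

\section{The computation of $Z_{a,b}(T)$}\label{computationofZ}

In this section we pass from the nearby cycles to the exponential sums. Put $\mathcal{B}=W_m^\times\times W_{m-1}^{n-1}$. The formulas $v_0=b_0$ and $v_i=[u_i]+\varpi b_i$ identify $X$ with the trivial vector bundle $\A^n\times\mathcal{B}$, with fibre coordinates $(x,u)$. The supersingular points of the divisor $x=0$ form its zero section. Let $\mathcal{P}=\A^n\times\mathcal{B}$ be the dual bundle, with coordinates $(a,b)$. A pair $(a,b)\in k_f^n\times B_f$ defines a point of $\mathcal{P}(k_f)$.

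Put $\mathcal{U}=\mathbb{G}_m\times\A^{n-1}$. Let $\FF$ be the sheaf on $\mathcal{U}\times\mathcal{P}$ obtained by tensoring the pullback of $\LL$ with the Artin--Schreier sheaf of $\psi(a_0x+\sum a_iu_i)$. Its restrictions $\FF_{a,b}$ to $\mathcal{U}$ are lisse with finite monodromy. By \eqref{traceofL} and Grothendieck's trace formula,
\begin{equation}\label{grothendieck}
Z_{a,b}(T)=\prod_i\det\big(1-T\,\Fr_f\mid H^i_c(\mathcal{U},\FF_{a,b})\big)^{(-1)^{n-i}}.
\end{equation}

\begin{lem}\label{generic}
There is a dense open $\Omega\subset\mathcal{P}$ with the following property. If $(a,b)\in k_f^n\times B_f$ maps to $\Omega$, then $Z_{a,b}(T)$ is a polynomial, its nontrivial reciprocal zeros have absolute value $q^{fn/2}$, and
\[
Z^{\mathrm{triv}}_{a,b}(T)=\det\big(1-T\,(d_b^{-1},\Fr_f)\mid V^{I_\infty}\big).
\]
\end{lem}

\begin{proof}
On $X$ there is a triangle $j_!\LL\to Rj_*\LL\to\mathcal{K}$, where $\mathcal{K}$ is supported on $x=0$ and has stalks $R\Gamma(I_\infty,(R\Psi\LL)_c)$. By Theorem \ref{vanishing}, $\mathcal{K}$ is supported on the zero section. By Theorem \ref{supersingular}, its stalk at $b$ is $R\Gamma(I_\infty,V)[1-n]$.

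Apply the Fourier transform of the vector bundle $X\to\mathcal{B}$ to this triangle. We use two of its properties: the transforms defined with and without compact supports agree, and the transform preserves perversity \cite{KL85}, \cite[Th\'eor\`emes 1.3.1.1, 1.3.2.3]{Lm87}. We compute the outer terms with compact supports and the middle term without. By generic base change \cite[Th.\ finitude, 1.9]{De77}, on a dense open subset of $\mathcal{P}$ the stalks form a Frobenius-equivariant triangle
\[
R\Gamma_c(\mathcal{U},\FF_{a,b})\to R\Gamma(\mathcal{U},\FF_{a,b})\to R\Gamma(I_\infty,V)[1-n].
\]

Since $j$ is affine, $j_!\LL[\dim X]$ and $j_!\LL^\vee[\dim X]$ are perverse. A perverse sheaf on $\mathcal{P}$ is generically concentrated in degree $-\dim\mathcal{P}$. So after shrinking to a dense open $\Omega$, the groups $H_c^i(\mathcal{U},\FF_{a,b})$ and $H_c^i(\mathcal{U},\FF_{a,b}^\vee)$ vanish for $i\neq n$. By Poincar\'e duality, $H^{n-1}(\mathcal{U},\FF_{a,b})=0$. The triangle now gives an exact sequence
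\[
0\to V^{I_\infty}\to H^n_c(\mathcal{U},\FF_{a,b})\to H^n(\mathcal{U},\FF_{a,b}).
\]
By Deligne's theorem \cite[\S3.3]{De80}, $H_c^n$ has weights at most $n$ and $H^n$ has weights at least $n$. Hence $H^n_c/V^{I_\infty}$ is pure of weight $n$. On $V^{I_\infty}$, Frobenius acts as $(d_b^{-1},\Fr_f)$, which is pure of weight $n-1$ by \S\ref{supercuspidals}. The lemma follows from \eqref{grothendieck}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
(1) The conditions $(a,\sigma^jb)\in\Omega$ for $0\leq j<t$ define a dense open subset of $\mathcal{P}$. The module $H_{\sigma b}$ is the Frobenius twist of $H_b$. The relative Frobenius $H_b\to H_{\sigma b}$ is an isogeny over $k_f$, given over $\kb$ by an element of $\oo_D$ of valuation one. Hence $d_{\sigma^jb}$ is conjugate to $\Pi^jd_b\Pi^{-j}$ under $\OD$. By Lemma \ref{generic},
\[
\prod_{j=0}^{t-1}Z^{\mathrm{triv}}_{a,\sigma^jb}(T)=\det\Big(1-T\,(d_b^{-1},\Fr_f)\ \Big|\ \bigoplus_{j=0}^{t-1}(V^{(j)})^{I_\infty}\Big).
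\]
Taking $I_\infty$-invariants in \eqref{sumformula} gives the formula.

(2) The pairs $(a,b)$ that do not map to $\Omega$ have measure $O(q^{-f})$. By constructibility, the dimensions of the groups in \eqref{grothendieck} are bounded on $\mathcal{P}$. So $z(a,b)=O(q^{f(n-1)/2})$ for all $(a,b)$. The trace of $(d_b^{-1},\Fr_f)$ on $V^{I_\infty}$ satisfies the same bound, and $|\tr\pi'(d_b)|\leq\dim\pi'$. By Lemmas \ref{generic} and \ref{equidistribution}, the double integral in the theorem is therefore
\[
\int_{\OD\Pi^f}\tr\big((d^{-1},\Fr_f)\mid V^{I_\infty}\big)\,\tr\pi'(d)\,dd+O\big(q^{\frac{f(n-1)}{2}-f}\big).
\]
Averaging \eqref{averageformula} over $w\in\Fr_fI_\infty$ shows that the main term is $q^{f(n-1)/2}\tr(\Fr_f\mid\varphi_\pi^{I_\infty})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reciprocity}]
Since $\varphi_\pi$ is irreducible and its determinant has finite order, it has finite image. The closed subgroup of $\mathrm{Gal}(\overline{F}/F)$ generated by $w$ meets the inertia group trivially, because $\deg w\neq0$. So every sufficiently large finite extension $L$ fixed by $w$ has $f_L=f_0$, and its inertia group $I_L$ lies in the kernel of $\varphi_\pi$. Then $\varphi_\pi^{I_\infty}=\varphi_\pi$ and $\Fr_f\in w^{1+N!}I_L$. Hence $\varphi_\pi(\Fr_f)=\varphi_\pi(w)$ for large $N$, and part (2) of the theorem applies.
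\end{proof}

\begin{rmk}
Here is a check on the normalizations. Let $n=1$, and let $\pi=\chi$ be a tame unitary character whose restriction to $\oo^\times$ has order $e$. Take $m=f=1$ and $E(X)=X^e-\varpi$, so that $\xi(x)=\varpi-[x]^e$. For $a\neq0$ we get $S_r(a,b)=-\chi(-b_0)^{-r}$, so $Z_{a,b}(T)=1-\chi(-b_0)^{-1}T$. The theorem predicts the reciprocal zero $\chi(N_{L/F}\varpi_L)\chi(b_0\varpi)^{-1}$. The two agree, since $N_{L/F}\varpi_L=(-1)^{e+1}\varpi$ and $\chi(-1)^e=1$.
\end{rmk}

\section{Odd orthogonal groups}\label{orthogonal}

In this section we insert Corollary \ref{reciprocity} into the method of \cite{A16}. Let $\pi$ now be a generic irreducible supercuspidal representation of the split group $SO_{2\ell+1}(F)$, and fix a nontrivial additive character $\psi_F$ of $F$. Jiang and Soudry \cite{JS03,JS04} proved that its parameter $\varphi_\pi:W_F\to Sp_{2\ell}(\mathbb{C})$ is a sum of distinct irreducible symplectic representations, and that
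\[
\gamma(s,\pi\times\tau,\psi_F)=\gamma(s,\varphi_\pi\otimes\varphi_\tau,\psi_F)
\]
for every supercuspidal representation $\tau$ of a general linear group.

Let $\mathcal{T}(\pi)$ be the set of unitary supercuspidal representations $\tau$ of the groups $GL_{n_\tau}(F)$, $n_\tau\leq2\ell$, for which $\gamma(s,\pi\times\tau,\psi_F)$ has a pole at $s=1$. For such a $\tau$, write $z_\tau(a,b)$ for the quantity $z(a,b)$ formed from the type of $\tau$, and $\tau'$ for its Jacquet--Langlands transfer.

\begin{cor}
Let $w\in W_F$ have degree $f_0>0$, and let $L$ be a sufficiently large finite extension of $F$ fixed by $w$. Then, with $f=f_0(1+N!)$,
\[
\tr\varphi_\pi(w)=\lim_{N\to\infty}\sum_{\tau\in\mathcal{T}(\pi)}q^{-\frac{f(n_\tau-1)}{2}}\iint z_\tau(a,b)\,\tr\tau'(d_b)\,da\,db .
\]
This holds for every $p$ and every depth.
\end{cor}

\begin{proof}
For unitary $\tau$, the gamma factor has a pole at $s=1$ exactly when $L(s,\varphi_\pi^\vee\otimes\varphi_\tau^\vee)$ has a pole at $s=0$. Since $\varphi_\pi$ is self-dual, this happens exactly when $\varphi_\tau$ occurs in $\varphi_\pi$. Thus $\varphi_\pi=\bigoplus_{\tau\in\mathcal{T}(\pi)}\varphi_\tau$. Each $\varphi_\tau$ is symplectic, so $\tau$ has trivial central character, and Corollary \ref{reciprocity} applies to it.
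\end{proof}

\end{document}
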